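\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf{1}}

\begin{document}

\title[Harnack inequalities in infinite dimensions]{Harnack Inequalities for Infinite-Dimensional Kimura Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a parabolic Harnack inequality, with no power or logarithm, for Kimura diffusions with a continuum of demes. These are stochastic heat equations on the circle with values in a simplex, driven by space-time white noise that degenerates on the faces. The result covers any number of alleles, Lipschitz mutation and recombination, and bounded measurable selection depending on the whole population. For two alleles, the variance of the noise may be any continuous function that vanishes at the endpoints and is bounded below by a multiple of $(p(1-p))^\alpha$ with $\alpha<2$. The constant does not depend on its modulus of continuity, and the inequality can fail when $\alpha=2$. With positive mutation rates, the transition density with respect to the invariant measure is bounded above and below. For two alleles without mutation, we prove a boundary Harnack principle at the absorbing states.
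\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:Introduction}

Kimura diffusions describe the frequencies of finitely many alleles in a large population. Their generators are degenerate elliptic operators on manifolds with corners \cite{EM_book}. Epstein and Mazzeo \cite{EM_Harnack} and Epstein and Pop \cite{EP} proved that these operators satisfy the parabolic Harnack inequality when the drift points strictly inward. The constants in those results depend on the dimension. They give no information about a population spread over a continuous habitat, which is the limit of the stepping stone model as the number of demes tends to infinity \cite{Shiga}. In this article we prove a Harnack inequality for that limit.

Let $\TT:=\RR/\ZZ$, let $K\geq2$, and set
$$
\Sigma:=\Big\{p\in[0,1]^K:\ \sum_{i=1}^Kp_i=1\Big\},\qquad E:=C(\TT;\Sigma).
$$
The profile $X_t\in E$ of allele frequencies solves the equation
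\begin{equation}
\label{eq:SPDE}
\partial_tX=\partial_x^2X+b(x,X)+a(x,X)\,s(x,X_t)+a^{1/2}(x,X)\,\dot W,
\end{equation}
where $\dot W$ is an $\RR^K$-valued space-time white noise. The matrix $a$ describes genetic drift, and the vector field $b$ describes mutation and recombination. Both are evaluated at the local frequencies $X=X_t(x)$. The vector $s$ of fitnesses may depend on the entire profile. We write $|\cdot|$ for the $\ell^1$-norm on $\RR^K$.

\begin{assump}[Coefficients of the equation]
\label{assump:Coeff}
There are constants $\Lambda\geq1$ and $\alpha\in[1,2)$ such that the following hold.
\begin{enumerate}
\item[1.] The matrix $a(x,p)$ is continuous on $\TT\times\Sigma$, and has one of two forms.
\begin{enumerate}
\item[(I)] We have $K=2$ and $a_{11}=a_{22}=-a_{12}=-a_{21}=\sigma^2$, where $\sigma\geq0$ vanishes at the two vertices of $\Sigma$, and
$$
\Lambda^{-1}(p_1p_2)^\alpha\leq\sigma^2(x,p)\leq\Lambda.
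$$
\item[(II)] The number $K$ is arbitrary, $\alpha=1$, and $a_{ij}=\gamma(x)(p_i\delta_{ij}-p_ip_j)$, where $\Lambda^{-1}\leq\gamma\leq\Lambda$.
\end{enumerate}
\item[2.] The function $b:\TT\times\Sigma\to\RR^K$ is continuous, $\sum_ib_i=0$, and $b_i(x,p)\geq0$ when $p_i=0$. Moreover, $|b|\leq\Lambda$ and $|b(x,p)-b(x,q)|\leq\Lambda|p-q|$.
\item[3.] The function $s:\TT\times E\to\RR^K$ is Borel measurable, and
$$
\int_\TT s(x,u)\cdot a(x,u(x))\,s(x,u)\,dx\leq\Lambda,\quad\forall\,u\in E.
$$
\end{enumerate}
\end{assump}

We do not assume that \eqref{eq:SPDE} has a unique solution. In \S\ref{sec:Construction} we construct a strong Markov family of weak solutions, $\{\PP_u\}_{u\in E}$, by taking a subsequential limit of stepping stone models and then adding the selection term by a change of measure. We denote its semigroup by $\{P_t\}_{t\geq0}$. Our results hold for every family obtained in this way. When uniqueness in law is known, they are statements about the unique solution. This is so for the stochastic Fisher--KPP equation and its variants \cite{Shiga,AT}; see also \cite{KT}.

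For $u\in E$, let $\bar u:=\int_\TT u\,dx$. For $\rho>0$, let
$$
F_\rho:=\{v\in E:\ \bar v_i\geq\rho\hbox{ for all }i\}.
$$
Our main result is the following.

\begin{thm}[Harnack inequality]
\label{thm:Harnack}
Suppose that Assumption \ref{assump:Coeff} holds, and let $T>0$.
\begin{enumerate}
\item[(a)] For every $\rho\in(0,1/K]$, there is a constant $H=H(K,\alpha,\Lambda,T,\rho)$ such that, for all Borel functions $f:E\to[0,\infty)$,
\begin{equation}
\label{eq:Harnack_a}
\sup_{u\in E}P_tf(u)\leq H\inf_{v\in F_\rho}P_tf(v),\quad\forall\,t\geq T.
\end{equation}
\item[(b)] Suppose also that there is $\beta>0$ such that $b_i(x,p)\geq\beta$ whenever $p_i=0$. Then there is a constant $H=H(K,\alpha,\Lambda,T,\beta)$ such that, for all Borel functions $f:E\to[0,\infty)$,
\begin{equation}
\label{eq:Harnack_b}
\sup_{u\in E}P_tf(u)\leq H\inf_{v\in E}P_tf(v),\quad\forall\,t\geq T.
\end{equation}
\end{enumerate}
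\end{thm}

The hypothesis in part (b) is the positivity condition of \cite{EM_Harnack,EP}. Part (a) needs no such condition. As in the theorem of Krylov and Safonov \cite{KS}, the constants do not depend on the regularity of the leading coefficient $\sigma$. The restriction $\alpha<2$ in part (a) cannot be relaxed (Remark \ref{rmk:Sharpness}).

When $K=2$ and $b=0$, the constant profiles $e_1=(1,0)$ and $e_2=(0,1)$ are absorbing. We let $E^\circ:=E\setminus\{e_1,e_2\}$.

\begin{thm}[Boundary Harnack principle]
\label{thm:Boundary}
Suppose that Assumption \ref{assump:Coeff} holds in case \textup{(I)}, that $b=0$, and that $|s|\leq\Lambda$. For every $T>0$, there is a constant $H=H(\alpha,\Lambda,T)$ such that, for all Borel functions $f:E\to[0,\infty)$ vanishing at $e_1$ and $e_2$,
$$
\sup_{u\in E^\circ}\frac{P_tf(u)}{\bar u_1\bar u_2}\leq H\inf_{v\in E^\circ}\frac{P_tf(v)}{\bar v_1\bar v_2},\quad\forall\,t\geq T.
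$$
\end{thm}

\begin{cor}[Transition densities and long-time behavior]
\label{cor:Densities}
Under Assumption \ref{assump:Coeff}, the operator $P_t$ is strong Feller for all $t>0$. Moreover, the following hold for all $u\in E$ and all Borel sets $B\subseteq E$, with constants $C,c>0$ independent of $u$ and $B$.
\begin{enumerate}
\item[(a)] Under the hypotheses of Theorem \ref{thm:Harnack}\,\textup{(b)}, there is a unique invariant probability measure $\pi$. We have $H^{-1}\pi(B)\leq P_t(u,B)\leq H\pi(B)$ for $t\geq T$, and
$$
|P_t(u,B)-\pi(B)|\leq Ce^{-ct}\pi(B),\quad\forall\,t\geq1.
$$
\item[(b)] Under the hypotheses of Theorem \ref{thm:Boundary}, there is a unique quasi-stationary distribution $\pi^\circ$ on $E^\circ$. If $u\in E^\circ$, then
$$
\big|\PP_u(X_t\in B\mid X_t\in E^\circ)-\pi^\circ(B)\big|\leq Ce^{-ct}\pi^\circ(B),\quad\forall\,t\geq1.
$$
\end{enumerate}
\end{cor}

The finite-dimensional proofs do not apply to \eqref{eq:SPDE}. Moser's iteration, used in \cite{EM_Harnack}, needs a doubling measure. Sturm's argument \cite{Sturm}, used in \cite{EP}, transfers the inequality from a model operator by Girsanov's Theorem. We treat the selection term in that spirit. But here there is no model operator for which the inequality is known, and a change of measure cannot alter the coefficient $a$.

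Our approach is to add a drift to a solution started at $v$, the \emph{follower}, so that it meets a solution started at $u$, the \emph{leader}. The degeneracy obstructs this in one direction. The follower can lose an allele at a finite cost, in the sense of Girsanov's Theorem, but it cannot gain one at a place where it has none. We therefore first move the follower slightly to the inner side of the leader, so that it has a surplus of every rare allele. From that position the two can be coupled with probability $1/2$, at a cost lower than that of the first move. Making many such attempts within a short time $\tau$ gives the growth estimate
\begin{equation}
\label{eq:Growth}
P_\tau f(u)\leq e^{C/\tau}P_\tau f(v)+e^{-\tau^{-\delta}}\sup_Ef,
\end{equation}
for $v$ bounded away from $\partial\Sigma$ and some small $\delta>0$. The last term is removed by iterating \eqref{eq:Growth} along a summable sequence of time steps.

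\subsection{Outline of the article}
In \S\ref{sec:Construction} we collect two standard estimates and construct the process. The coupling is carried out in \S\ref{sec:Coupling}. In \S\ref{sec:Control} we give two lower bounds for the probability that a solution reaches a prescribed set. We combine these results in \S\ref{sec:Harnack} to prove \eqref{eq:Growth} and Theorem \ref{thm:Harnack}. The proofs of Theorem \ref{thm:Boundary} and Corollary \ref{cor:Densities} are in \S\ref{sec:Boundary}.

\subsection{Comparison with previous research}
In finite dimensions, Zhang and Du \cite{ZD} proved H\"older estimates of Krylov--Safonov type for square-root diffusions with measurable coefficients. Their estimates and those of \cite{EM_Harnack,EP} are local in the state space. Ours are global in the state variable, and they do not contain those results. Local Harnack inequalities often fail in infinite dimensions. Bass and Gordina \cite{BG} showed this for Brownian motion and for a large class of Ornstein--Uhlenbeck processes, while Bendikov and Saloff-Coste \cite{BSC} obtained positive results on spaces such as infinite tori. Even the global inequality \eqref{eq:Harnack_b} fails for the linear heat equation with additive noise, because distinct Gaussian measures with the same covariance never have a bounded relative density.

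The usual substitutes are Wang's inequality $(P_tf(u))^p\leq C(t,u,v)P_tf^p(v)$, with $p>1$, and its logarithmic version \cite{Wang97}. For equations with additive noise and strong damping, such inequalities lead to ultracontractivity \cite{Wang07,Liu}. For multiplicative space-time white noise, Wang and Zhang \cite{WZ} proved the logarithmic version for Lipschitz, nondegenerate coefficients. Scarpa and Zanella \cite{SZ} proved the strong Feller property for a different class of equations with degenerate multiplicative noise. We know of no published Harnack inequality for \eqref{eq:SPDE}, even for two alleles and $\sigma^2=p_1p_2$.

For the stochastic Fisher--KPP equation on the circle, Fan and Tough \cite{FT} used moment duality to prove that the conditioned law converges weakly to a unique quasi-stationary distribution. They left open whether the convergence holds in total variation. Corollary \ref{cor:Densities}\,(b) gives uniform convergence of the densities, and uses no duality.

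Several ingredients of the proof are borrowed. Coupling by change of measure is due to Arnaudon, Thalmaier and Wang \cite{ATW}, and a feedback that blows up at the final time was used by Wang \cite{Wang11}. The $L^1$-estimate for the difference of two solutions goes back to Yamada and Watanabe \cite{YW}, and Mueller \cite{Mueller} used the total mass of the difference to couple stochastic heat equations. The last iteration is an absorption argument of the kind introduced by Bombieri and Giusti \cite{BoG}.

\subsection{Notations and conventions}
We set $\nu:=2-\alpha\in(0,1]$. We write $\|u\|_\infty:=\sup_x|u(x)|$ and $\|u\|_1:=\int|u|\,dx$, and we give $E$ the uniform topology. The semigroup generated by $\partial_x^2$ on $\TT$ is denoted by $S_t$. For $u\in E$, the function $S_tu$ is Lipschitz with constant $(\pi t)^{-1/2}$. For $\eta>0$, we let
$$
E_\eta:=\{v\in E:\ v_i(x)\geq\eta\hbox{ for all }i\hbox{ and }x\}.
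$$
The letters $C$ and $c$ denote positive constants that depend only on $K,\alpha,\Lambda$ and on the parameters $h,\eta,\rho,\beta,T$, when these are fixed in the statement being proved. The same applies to the threshold in the phrase ``for small $\tau$''.

\section{Construction of a continuous Markov process}
\label{sec:Construction}

The result of this section is Proposition \ref{prop:Limit}, which produces the process from stepping stone models. We first state two estimates that hold both for the continuous habitat and for its discretizations.

\subsection{Distribution estimates}
We say that a continuous $E$-valued process $X$ solves the \emph{neutral equation with additional drift $\xi$} if, for all smooth $\varphi:\TT\to\RR^K$,
\begin{equation}
\label{eq:Martingale_problem}
M_t(\varphi):=\langle X_t-X_0,\varphi\rangle-\int_0^t\big(\langle X_r,\varphi''\rangle+\langle b(X_r)+\xi_r,\varphi\rangle\big)\,dr
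\end{equation}
is a continuous martingale with bracket $\int_0^t\langle\varphi,a(X_r)\varphi\rangle\,dr$. Weak solutions of \eqref{eq:SPDE} correspond to $\xi=as$. The martingales $M(\varphi)$ define a martingale measure \cite{Walsh}, and
\begin{equation}
\label{eq:Mild}
X_t=S_tX_0+\int_0^tS_{t-r}\xi_r\,dr+Z_t,\qquad Z_t:=\int_0^tS_{t-r}\big(b(X_r)\,dr+dM_r\big).
\end{equation}

For $N\geq2$, let $\TT_N:=N^{-1}\ZZ/\ZZ$, with the uniform probability measure, and let $\Delta_N$ be the second difference quotient on $\TT_N$. The \emph{stepping stone model with additional drift $\xi$} is the system on $\Sigma^{\TT_N}$ given by
\begin{equation}
\label{eq:Lattice}
\begin{aligned}
dX(x)&=\big(\Delta_NX(x)+b^N(x,X(x))+\xi(x)\big)\,dt+dM(x),\\
d\langle M_i(x),M_j(y)\rangle&=N\one_{\{x=y\}}\,a^N_{ij}(x,X(x))\,dt.
\end{aligned}
\end{equation}
Here $b^N(x,\cdot)$ is the Bernstein polynomial of degree $N$ of $b(x,\cdot)$. In case (II) we take $a^N:=a$. In case (I) we replace $\sigma^2$ by the $N$-Lipschitz function
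$$
\sigma_N^2(x,p):=\min_{q\in\Sigma}\{\sigma^2(x,q)+N|p-q|\}.
$$
These coefficients satisfy Assumption \ref{assump:Coeff} with the same constants, and converge uniformly to $a$ and $b$. The mild formula \eqref{eq:Mild} holds with $S^N_t:=e^{t\Delta_N}$. We restrict elements of $E$ to $\TT_N$, and extend functions on $\TT_N$ by linear interpolation. In arguments on the lattice, integrals and norms refer to $\TT_N$.

\begin{lem}[Size of the noise]
\label{lem:Noise}
On $\TT$, and on $\TT_N$ uniformly in $N$, for any additional drift and for small $\tau$, we have
$$
\PP\Big(\sup_{t\leq\tau}\|Z_t\|_\infty\geq\tau^{1/5}\Big)\leq\exp(-\tau^{-1/12}).
$$
\end{lem}

\begin{proof}
This is a standard chaining estimate; compare \cite{AJM}. The drift $b$ contributes at most $\Lambda\tau$. The eigenvalue of $-\Delta_N$ at frequency $k$, with $|k|\leq N/2$, is comparable to $k^2$. Since $a$ is bounded, Parseval's identity shows that the increment of the stochastic integral between $(t,x)$ and $(t',x')$ is the terminal value of a continuous martingale with bracket at most $C(|x-x'|+|t-t'|^{1/2})$. The increments are therefore sub-Gaussian with this variance. Cover $[0,\tau]\times\TT$ by $C\tau^{-1/2}$ boxes of spatial width $\tau^{1/2}$. Chaining in each box, and the fact that $Z_0=0$, bound the probability by $C\tau^{-1/2}\exp(-c\tau^{2/5}/\tau^{1/2})$.
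\end{proof}

For $\xi=a\vartheta$ we set $|\xi|_a^2:=\vartheta\cdot a\vartheta$, and we set $|\xi|_a^2:=\infty$ if $\xi$ is not in the range of $a$. If $\sum_i\xi_i=0$, then
\begin{equation}
\label{eq:Cost}
|\xi|^2_{a(x,p)}\leq4\Lambda\sum_{i=1}^K\frac{\xi_i^2}{p_i^\alpha},
\end{equation}
with the convention $0/0=0$. To see this, take $\vartheta=(\xi_1/\sigma^2,0)$ in case (I), and $\vartheta_i=\xi_i/(\gamma p_i)$ in case (II). The \emph{cost} of a predictable drift $\xi$ is
$$
\cC_t:=\int_0^t\int|\xi_r(x)|^2_{a(x,X_r(x))}\,dx\,dr.
$$

\begin{lem}[Change of measure]
\label{lem:Girsanov}
Let $X$ solve \eqref{eq:Martingale_problem} or \eqref{eq:Lattice} under $\PP$. If the total cost of $\xi$ is at most a constant $L$, then there is an equivalent probability measure $\QQ$ under which $\xi$ is added to the drift of $X$. For all random variables $0\leq F\leq1$, we have
$$
(\EE_\QQ F)^2\leq e^L\,\EE_\PP F,\qquad(\EE_\PP F)^2\leq e^L\,\EE_\QQ F,\qquad|\EE_\PP F-\EE_\QQ F|\leq(e^L-1)^{1/2}.
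$$
\end{lem}

\begin{proof}
Write $\xi=a\vartheta$, and let $D=d\QQ/d\PP$ be the stochastic exponential of $\iint\vartheta\cdot dM$, a martingale with bracket $\cC$. Then $\EE_\PP D^2\leq e^L$ and $\EE_\QQ D^{-2}\leq e^L$. Apply Girsanov's Theorem and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Stepping stone models and their limits}
When $\xi=0$, the martingale problem \eqref{eq:Lattice} is well posed. In case (I) this is the theorem of Yamada and Watanabe \cite{YW}. In case (II) the generator is a generalized Kimura operator with smooth coefficients on a product of simplices, and well-posedness is proved in \cite{EM_book}. We denote the semigroup by $P^N_t$.

\begin{lem}[Coupling of two stepping stone models]
\label{lem:Coupling}
Let $\xi^X$ and $\xi^Y$ be continuous functions of $(t,X,Y)\in[0,t_1]\times\Sigma^{\TT_N}\times\Sigma^{\TT_N}$ whose components add up to zero at every site. Suppose that $\xi^X_i(x)\geq0$ when $X_i(x)=0$, and that $\xi^Y_i(x)\geq0$ when $Y_i(x)=0$. Then, from any initial data, there are solutions $X$ and $Y$ of \eqref{eq:Lattice} with these additional drifts, on a common filtered space, such that $w:=Y-X$ satisfies
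\begin{equation}
\label{eq:Tanaka}
dw_i^\pm\leq\Big(\Delta_Nw_i^\pm\pm\one_{\{\pm w_i>0\}}\big(b^N_i(Y)-b^N_i(X)+\xi^Y_i-\xi^X_i\big)\Big)dt+d(\textup{martingale}).
\end{equation}
\end{lem}

\begin{proof}
We specify the joint covariance at a site where $X(x)=p$ and $Y(x)=q$. In case (I) we use the same Brownian motion for both processes, and note that
$$
(\sigma_N(x,p)-\sigma_N(x,q))^2\leq|\sigma_N^2(x,p)-\sigma_N^2(x,q)|\leq2N|p_i-q_i|.
$$
In case (II), let $(I,J)$ be a pair of random indices with law
$$
\delta_{ij}\min(p_i,q_i)+2(p_i-q_i)^+(q_j-p_j)^+/|p-q|.
$$
The marginals are $p$ and $q$. We take $N\gamma(x)$ times the covariance of the pair of basis vectors $(e_I,e_J)$. The variance of $\one_{\{J=i\}}-\one_{\{I=i\}}$ is at most $|p_i-q_i|$.

In both cases the coefficients of the joint system are continuous, the drift points inward, and the normal variance vanishes on each face. A solution therefore exists \cite[Theorem 4.5.4]{EK}. We have $d\langle w_i(x)\rangle\leq C_N|w_i(x)|\,dt$, so $\pm w_i(x)$ has no local time at zero \cite[Lemma IX.3.3]{RY}. Tanaka's formula and the inequality $\one_{\{g>0\}}\Delta_Ng\leq\Delta_Ng^+$ give \eqref{eq:Tanaka}.
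\end{proof}

Taking $\xi^X=\xi^Y=0$ and summing \eqref{eq:Tanaka}, we obtain $\EE\|w_t\|_1\leq e^{\Lambda t}\|w_0\|_1$. Hence, if $f$ is Lipschitz for $\|\cdot\|_1$ with constant $C_f$, then
\begin{equation}
\label{eq:Lipschitz}
|P^N_tf(u)-P^N_tf(v)|\leq C_fe^{\Lambda t}\|u-v\|_{L^1(\TT_N)}\leq C_fe^{\Lambda t}\|u-v\|_\infty.
\end{equation}
The norm $\|\cdot\|_1$ generates the Borel $\sigma$-algebra of $E$, so such functions are dense in $L^1(\mu)$ for every finite measure $\mu$ on $E$.

\begin{prop}[Limits of stepping stone models]
\label{prop:Limit}
There is a subsequence along which, for every $u\in E$, the law of the stepping stone model started at $u$ converges weakly on $C([0,\infty);E)$. For any such subsequence, the limits $\{\PP^0_u\}_{u\in E}$ solve \eqref{eq:Martingale_problem} with $\xi=0$, and form a strong Markov family whose semigroup $P^0_t$ preserves $C_b(E)$.
\end{prop}

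\begin{proof}
We have $S^N_tu\to S_tu$ uniformly. Together with the bounds on increments in the proof of Lemma \ref{lem:Noise}, this gives tightness, uniformly for $u$ in compact sets. Limit points solve \eqref{eq:Martingale_problem}, because the coefficients are continuous and converge uniformly. Choose a subsequence along which the laws converge for all $u$ in a countable dense set. By the bound $\EE\|w_t\|_1\leq e^{\Lambda t}\|w_0\|_\infty$, the finite-dimensional distributions then converge for every $u$, and their limits depend continuously on $u$. By tightness, the same is true of the laws. For $f$ as in \eqref{eq:Lipschitz}, we have $P^N_tf\to P^0_tf$ uniformly on compact sets, so the Markov property passes to the limit. The strong Markov property follows from the continuity of the paths and of $u\mapsto\PP^0_u$.
\end{proof}

We fix such a subsequence, and we define $\PP_u$ by adding the drift $as$ to $\PP^0_u$, as in Lemma \ref{lem:Girsanov}. The density is a multiplicative functional, so $\{\PP_u\}_{u\in E}$ is a strong Markov family of weak solutions of \eqref{eq:SPDE}. The cost up to time $t$ is at most $\Lambda t$. Thus, for $0\leq F\leq1$ depending on the path up to time $t$,
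\begin{equation}
\label{eq:Selection}
(\EE_uF)^2\leq e^{\Lambda t}\,\EE^0_uF,\qquad(\EE^0_uF)^2\leq e^{\Lambda t}\,\EE_uF.
\end{equation}

\section{Coupling from the inner side}
\label{sec:Coupling}

In this section we compare the laws started at two nearby profiles, $u$ and $v$. The essential hypothesis is \eqref{eq:Hyp_2} below. It says that any deficit of $v$ in an allele lies far from the places where that allele is rare.

\begin{prop}[Overlap of transition probabilities]
\label{prop:Overlap}
Let $0<h\leq1/(4K)$. There are positive constants $c_0$ and $C_0$, depending only on $K,\alpha,\Lambda,h$, with the following property. Let $\tau,\eps\in(0,c_0]$, let $u,v\in E$, and set $R_i:=\{x:u_i(x)\leq2h\}$. Suppose that, for all $t\leq\tau$ and all $i$,
\begin{gather}
\label{eq:Hyp_1}
\|u-v\|_\infty\leq\eps,\qquad\|S_tu-u\|_\infty\leq h/4,\\
\label{eq:Hyp_2}
S_t(v_i-u_i)^-\leq c_0\tau^{1/\nu}\quad\hbox{on }R_i.
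\end{gather}
Then, for all Borel functions $0\leq f\leq1$,
\begin{equation}
\label{eq:Overlap}
P^0_\tau f(u)\leq\frac12+2\exp(C_0\eps^\nu/\tau)\,P^0_\tau f(v).
\end{equation}
\end{prop}

\begin{proof}
By density, we may assume that $f$ is Lipschitz for $\|\cdot\|_1$. It suffices to prove \eqref{eq:Overlap} for $P^N_\tau$ with $N$ large. For such $N$, the hypotheses hold for $S^N_t$, with $h/3$ in place of $h/4$ and $2c_0$ in place of $c_0$ in \eqref{eq:Hyp_2}. The constants $C$ below do not depend on $c_0\leq1$.

\setcounter{step}{0}
\begin{step}[Choice of the drifts]
Fix $t_1<\tau$, and set
$$
\lambda_t:=\frac2{\nu(\tau-t)},\qquad\theta_t:=\exp\Big(-\int_0^t\lambda_r\,dr\Big)=\Big(1-\frac t\tau\Big)^{2/\nu}.
$$
At each site $x$, choose $j=j(x)$ with $u_j(x)\geq1/K$. Then $x\notin R_j$. With $w=Y-X$, define
$$
\xi^X:=\lambda\sum_{i:\,x\in R_i}w_i^-\,(e_j-e_i),\qquad\xi^Y:=\xi^X-\lambda w.
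$$
If $x\in R_i$, then
\begin{equation}
\label{eq:Rare}
\xi^X_i=-\lambda w_i^-,\quad w_i^-\leq X_i,\qquad\hbox{and}\qquad\xi^Y_i=-\lambda w_i^+,\quad w_i^+\leq Y_i.
\end{equation}
Let $\mu$ be the minimum of $X_i(x)$ and $Y_i(x)$ over all pairs $(i,x)$ with $x\notin R_i$. Multiply both drifts by a continuous cutoff that equals $1$ for $\mu\geq h$ and $0$ for $\mu\leq h/2$. By \eqref{eq:Rare}, Lemma \ref{lem:Coupling} applies. It gives a pair $(X,Y)$, started at $(u,v)$ and defined on $[0,t_1]$ under a probability measure $\QQ$.

Let $\cC^X$ and $\cC^Y$ be the costs of the two drifts. Let $L:=C_0\eps^\nu/\tau$, where $C_0$ is chosen below. Let $\zeta$ be the first time at which one of the following occurs:
$$
t=t_1,\qquad\mu\leq h,\qquad\cC^X_t\geq1/100,\qquad\cC^Y_t\geq L.
$$
Before time $\zeta$ the cutoff equals $1$, and \eqref{eq:Cost} and \eqref{eq:Rare} give
\begin{equation}
\label{eq:Cost_rates}
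|\xi^X|^2_{a^N(X)}\leq C\lambda^2\sum_{i}\one_{R_i}\,(w_i^-)^\nu,\qquad|\xi^Y|^2_{a^N(Y)}\leq C\lambda^2|w|^\nu.
\end{equation}
\end{step}

\begin{step}[Estimates of the costs]
Before time $\zeta$ we have $\xi^Y-\xi^X=-\lambda w$. Summing \eqref{eq:Tanaka} over $i$ and both signs, we see that $r\mapsto e^{-\Lambda r}\theta_r^{-1}S^N_{t-r}|w_r|(x)$, stopped at $\zeta$, is a nonnegative supermartingale on $[0,t]$. Hence
\begin{equation}
\label{eq:Mean_w}
\EE_\QQ\big[|w_t(x)|;\,t\leq\zeta\big]\leq C\theta_t\eps.
\end{equation}
We next use \eqref{eq:Tanaka} for $w_i^-$ alone. In case (I), the term containing $b^N$ is at most $\Lambda w_i^-$. In case (II), it is at most $\Lambda|w|$, which we bound by \eqref{eq:Mean_w}. Together with \eqref{eq:Hyp_2}, this gives, for $x\in R_i$,
$$
\EE_\QQ\big[w_i^-(t,x);\,t\leq\zeta\big]\leq
\begin{cases}
C\theta_t\,c_0\tau^{1/\nu}&\hbox{in case (I)},\\
C\theta_t\,(c_0\tau+\eps\tau)&\hbox{in case (II)}.
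\end{cases}
$$
In case (II) we have $\nu=1$, and $\eps\leq c_0$, so the first bound holds in both cases. Note that $\lambda_t^2\theta_t^\nu=4/(\nu\tau)^2$. By \eqref{eq:Cost_rates} and Jensen's inequality, we obtain
$$
\EE_\QQ\,\cC^X_\zeta\leq Cc_0^\nu,\qquad\EE_\QQ\,\cC^Y_\zeta\leq C\eps^\nu/\tau.
$$
We choose $c_0$ small and $C_0$ large, so that each of the events $\{\cC^X_\zeta\geq1/100\}$ and $\{\cC^Y_\zeta\geq L\}$ has probability at most $1/16$.
\end{step}

\begin{step}[Common alleles remain common]
Let $Z^X$ and $Z^Y$ be the noise terms in \eqref{eq:Mild}. By Lemma \ref{lem:Noise}, if $c_0$ is small, both are bounded by $\tau^{1/5}$ on an event of probability at least $15/16$. We work on this event, at times $t\leq\zeta$.

The kernel of $S^N_t$ has squared $L^2$-norm at most $Ct^{-1/2}$. Since $|\xi|^2\leq C|\xi|_a^2$, the Cauchy--Schwarz inequality gives
$$
\Big\|\int_0^tS^N_{t-r}\xi^X_r\,dr\Big\|_\infty\leq C\tau^{1/4}(\cC^X_t)^{1/2}\leq C\tau^{1/4}.
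$$
Hence $\|X_t-u\|_\infty\leq h/3+C\tau^{1/5}$. With $Z:=Z^Y-Z^X$, the function $y:=w-Z$ solves $\partial_ty=\Delta_Ny-\lambda(y+Z)$. The maximum principle gives $\|y_t\|_\infty\leq\eps+2\tau^{1/5}$, and so $\|w_t\|_\infty\leq\eps+4\tau^{1/5}$. Since $u_i>2h$ outside $R_i$, it follows that $\mu>h$ if $c_0$ is small. Combining this with Step 2, we obtain
\begin{equation}
\label{eq:Success}
\QQ(\zeta<t_1)\leq3/16.
\end{equation}
\end{step}

\begin{step}[Removal of the drifts]
Let $U(t,\cdot):=P^N_{\tau-t}f$. By Lemma \ref{lem:Girsanov}, there is a measure under which the drift $\xi^X$ is removed from $X$ up to time $\zeta$. Because \eqref{eq:Lattice} is well posed, the expectation of $U(\zeta,X_\zeta)$ under this measure is $P^N_\tau f(u)$; see \cite[\S6.1]{SV}. The cost is at most $1/100$, and so
$$
P^N_\tau f(u)\leq\EE_\QQ U(\zeta,X_\zeta)+\tfrac18.
$$
Removing $\xi^Y$ from $Y$ in the same way, and using $\sqrt z\leq\frac18+2z$, we obtain
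$$
\EE_\QQ U(\zeta,Y_\zeta)\leq\big(e^LP^N_\tau f(v)\big)^{1/2}\leq\tfrac18+2e^LP^N_\tau f(v).
$$
Finally, \eqref{eq:Success}, \eqref{eq:Lipschitz} and \eqref{eq:Mean_w} give
$$
\EE_\QQ\big[U(\zeta,X_\zeta)-U(\zeta,Y_\zeta)\big]\leq\tfrac3{16}+CC_f\theta_{t_1}\leq\tfrac14,
$$
if $t_1$ is close enough to $\tau$. Adding the three inequalities proves \eqref{eq:Overlap}.\qedhere
\end{step}
\end{proof}

\section{Lower bounds for hitting probabilities}
\label{sec:Control}

From now on we work on $\TT$. Lemma \ref{lem:Steering} moves the follower to the inner side of the leader. Its cost does not increase as the target approaches $\partial\Sigma$, and this is the geometric meaning of the condition $\alpha<2$. Lemma \ref{lem:Spreading} spreads every allele over the whole habitat.

\begin{lem}[Reaching the inner side]
\label{lem:Steering}
Let $\eta\in(0,1/K]$. For small $t$, for all $\eps\in(0,1]$ with $t^{1/5}\leq\eta\eps/2$, and for all $u\in E$ and $v\in E_\eta$, we have
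$$
\PP^0_v\big(\|X_t-(1-\eps)S_tu-\eps S_tv\|_\infty<t^{1/5}\big)\geq e^{-C/t}.
$$
\end{lem}

\begin{proof}
Define $\kappa:[0,t]\to[\eps,1]$ by requiring that $\kappa(0)=1$, that $\kappa(t)=\eps$, and that $\kappa^{\nu/2}$ be affine. Then $\dot\kappa^2\kappa^{-\alpha}\leq4/(\nu t)^2$. The path
$$
\phi_r:=(1-\kappa(r))S_ru+\kappa(r)S_rv
$$
starts at $v$ and solves the heat equation with source $\xi_r:=\dot\kappa(r)S_r(v-u)$. Its components are at least $\eta\kappa(r)$.

Add the drift $\xi$ until the first time at which $\|X_r-\phi_r\|_\infty=t^{1/5}$. Up to that time we have $X_i\geq\eta\kappa(r)/2$, so the cost is at most $C/t$ by \eqref{eq:Cost}. Under the new measure we also have $X-\phi=Z$ up to that time. By Lemma \ref{lem:Noise}, the event in the statement has probability at least $1/2$ under the new measure. Lemma \ref{lem:Girsanov} completes the proof.
\end{proof}

\begin{lem}[Spreading of the alleles]
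\label{lem:Spreading}
Let $\rho\in(0,1/K]$ and $\eta:=\rho/10$. There is $T_0=T_0(K,\alpha,\Lambda,\rho)>0$ such that, for every $T\in(0,T_0]$, we have
$$
\PP_v\big(X_t\in E_\eta\hbox{ for all }t\in[T,2T]\big)\geq c,\quad\forall\,v\in F_\rho.
$$
\end{lem}

\begin{proof}
By \eqref{eq:Selection}, it suffices to consider $\PP^0_v$. Let $\chi$ be the indicator function of $[0,1/(2K)]$. On the time interval $[T/2,2T]$, add the drift
$$
\xi_i:=\lambda X_i\Big(\chi(X_i)-\sum_jX_j\chi(X_j)\Big),
$$
where the constant $\lambda$ is chosen below. We have $|\xi_i|\leq\lambda X_i$, so the cost is at most $C\lambda^2$. Moreover, $\xi_i\geq\lambda X_i/2$ wherever $X_i\leq1/(2K)$. If $T_0$ is small, then with probability at least $1/2$ under the new measure we have $\|Z_t\|_\infty\leq\eta$ on $[0,2T]$. By Lemma \ref{lem:Girsanov}, it suffices to show that $X_t\in E_\eta$ for $t\in[T,2T]$ on this event.

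Fix $i$, and regard $y:=X_i-Z_i$ as a periodic function on $\RR$. Then $y\geq-\eta$ and $(\partial_t-\partial_x^2)y=\xi_i$. The function $y(T/2)=S_{T/2}v_i$ has mean at least $\rho$ and Lipschitz constant at most $T^{-1/2}$. Hence there is $x_0$ such that $y(T/2,x)\geq5\eta$ for $|x-x_0|\leq r_0:=\rho\sqrt T/2$.

Let $\Psi$ be a smooth nondecreasing function with $\Psi(z)=\eta(e^z-2)$ for $z\leq\log4$ and $\Psi(z)=3\eta$ for $z\geq2$. Set $V:=2/T$ and $k:=V+8/r_0$, and define
$$
\psi(t,x):=\Psi(z),\qquad z:=k\big(r_0/2+V(t-T/2)-|x-x_0|\big).
$$
For $t\geq T/2$, this function is constant near $x=x_0$, and so it is smooth. At $t=T/2$ we have $\psi<-\eta$ for $|x-x_0|\geq r_0$, and therefore $\psi\leq y$ everywhere. Where $\psi\leq2\eta$, we have $(\partial_t-\partial_x^2)\psi=\eta e^z(kV-k^2)<0$. We can therefore choose $\lambda=\lambda(\rho,T)$ so that
$$
(\partial_t-\partial_x^2)\psi\leq\tfrac\lambda2(\psi-\eta)^+.
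$$

The set $\{y<\psi\}$ is bounded in $[T/2,2T]\times\RR$. On this set $X_i\leq4\eta\leq1/(2K)$, so that $\xi_i\geq\frac\lambda2(y-\eta)^+$ and
$$
(\partial_t-\partial_x^2)(\psi-y)\leq\tfrac\lambda2(\psi-y).
$$
The weak maximum principle gives $y\geq\psi$. For $t\geq T$ and $|x-x_0|\leq1/2$, we have $z\geq k/2\geq2$. Thus $y\geq3\eta$ on $[T,2T]\times\TT$, and $X_i\geq2\eta$ there.
\end{proof}

\section{Harnack's inequality for infinite-dimensional Kimura diffusions}
\label{sec:Harnack}

We first prove the growth estimate \eqref{eq:Growth}. We then iterate it to obtain a Harnack inequality with a time lag, from which Theorem \ref{thm:Harnack} follows.

\subsection{The growth estimate}

\begin{prop}[Growth estimate]
\label{prop:Growth}
Let $\eta\in(0,1/K]$ and $\delta:=\nu/30$. For small $\tau$, inequality \eqref{eq:Growth} holds for all $u\in E$, all $v\in E_\eta$, and all bounded Borel functions $f\geq0$.
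\end{prop}

\begin{proof}
We assume that $0\leq f\leq1$, and we prove the estimate at time $2\tau$. Set
$$
\eps:=\tau^{1/10},\qquad\ell:=\lceil\tau^{-\nu/20}\rceil,\qquad\tau':=\tau/\ell.
$$
For $0\leq k\leq\ell$, let $t_k:=\tau+k\tau'$ and $r_k:=(k+1)\tau^{1/5}$. Note that $r_k\leq3\tau^{3/20}=o(\eps)$. Define
\begin{align*}
B_k&:=\{u'\in E:\ \|u'-S_{t_k}u\|_\infty\leq r_k\},\\
G_k&:=\{v'\in E:\ \|v'-(1-\eps)S_{t_k}u-\eps S_{t_k}v\|_\infty<t_k^{1/5}\}.
\end{align*}

\setcounter{step}{0}
\begin{step}[One attempt at coupling]
Let $u'\in B_k$ and $v'\in G_k$. We check that Proposition \ref{prop:Overlap} applies to this pair, with $h:=\eta/8$, time $\tau'$ and distance $3\eps$. For small $\tau$ we have $\|u'-v'\|_\infty\leq3\eps$. Since $S_{t_k}u$ is Lipschitz with constant $\tau^{-1/2}$, we have, for $t\leq\tau'$,
$$
\|S_tu'-u'\|_\infty\leq2r_k+C\ell^{-1/2}\leq h/4.
$$
This proves \eqref{eq:Hyp_1}. Let $g:=S_{t_k}u_i$. On the set $R_i=\{u_i'\leq\eta/4\}$ we have $g\leq3\eta/8$. On the set $\{v_i'<u_i'\}$ we have
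$$
\eps(\eta-g)\leq\eps(S_{t_k}v_i-g)\leq r_k+t_k^{1/5}=o(\eps),
$$
and so $g\geq7\eta/8$. The distance between these two sets is therefore at least $\eta\sqrt\tau/2$. By the Gaussian tail of the heat kernel, for $t\leq\tau'$ and small $\tau$,
$$
S_t(v_i'-u_i')^-\leq2e^{-\eta^2\ell/16}\leq c_0(\tau')^{1/\nu}\quad\hbox{on }R_i.
$$
This proves \eqref{eq:Hyp_2}. Since $\eps^\nu/\tau'\leq C/\tau$, we conclude that
\begin{equation}
\label{eq:Attempt}
P^0_{\tau'}F(u')\leq\tfrac12\sup_EF+e^{C/\tau}P^0_{\tau'}F(v')
\end{equation}
for all bounded Borel functions $F\geq0$.
\end{step}

\begin{step}[Repetition of the attempts]
Let $U_k:=P^0_{2\tau-t_k}f$ and $m_k:=\sup_{B_k}U_k$. Let $\omega:=\exp(-\tau^{-1/12})$. By Lemma \ref{lem:Noise}, a solution started in $B_k$ lies in $B_{k+1}$ at time $\tau'$ with probability at least $1-\omega$. Applying \eqref{eq:Attempt} to $F:=\min(U_{k+1},m_{k+1})$, we obtain
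$$
m_k\leq\omega+\tfrac12m_{k+1}+e^{C/\tau}\inf_{G_k}U_k,\quad\forall\,k<\ell.
$$
By Lemma \ref{lem:Steering} and the Markov property at time $t_k$, we have
$$
\inf_{G_k}U_k\leq e^{C/\tau}P^0_{2\tau}f(v).
$$
Also, $m_\ell\leq1$, and $P^0_{2\tau}f(u)\leq m_0+\omega$ by Lemma \ref{lem:Noise}. It follows that, for small $\tau$,
\begin{equation}
\label{eq:Neutral_growth}
P^0_{2\tau}f(u)\leq2^{-\ell}+3\omega+e^{C/\tau}P^0_{2\tau}f(v)\leq2^{1-\ell}+e^{C/\tau}P^0_{2\tau}f(v).
\end{equation}
\end{step}

\begin{step}[Addition of selection]
Using \eqref{eq:Selection} on both sides of \eqref{eq:Neutral_growth}, we obtain
$$
P_{2\tau}f(u)\leq2^{1-\ell/2}+e^{C/\tau}\big(P_{2\tau}f(v)\big)^{1/4}.
$$
For all $z\geq0$ we have $z\leq2^{-\ell}+2^{3\ell}z^4$. Applying this to the last term gives
$$
P_{2\tau}f(u)\leq3\cdot2^{-\ell/2}+e^{C/\tau}P_{2\tau}f(v).
$$
For small $\tau$, the first term on the right is at most $\exp(-(2\tau)^{-\delta})$.\qedhere
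\end{step}
\end{proof}

\subsection{Iteration of the growth estimate}
For a bounded Borel function $f\geq0$, we write
$$
M(t):=\sup_EP_tf.
$$
This is a nonincreasing function of $t$. By monotone convergence, it is enough to prove Theorems \ref{thm:Harnack} and \ref{thm:Boundary} for bounded $f$.

\begin{prop}[Harnack inequality with a time lag]
\label{prop:Lag}
Let $\rho\in(0,1/K]$, and let $T\in(0,T_0]$, where $T_0$ is given by Lemma \ref{lem:Spreading}. There is a constant $H=H(K,\alpha,\Lambda,T,\rho)$ such that
$$
M(t-T)\leq H\,P_tf(v),\quad\forall\,t\geq2T,\quad\forall\,v\in F_\rho.
$$
\end{prop}

\begin{proof}
Replacing $f$ by $P_{t-2T}f$, we may assume that $t=2T$. Let $J:=P_{2T}f(v)$. Lemma \ref{lem:Spreading} and the Markov property at time $2T-r$ give
$$
\inf_{E_\eta}P_rf\leq CJ,\quad\forall\,r\in[0,T].
$$
Apply Proposition \ref{prop:Growth} to the function $P_{r-\tau}f$. We find constants $A$ and $\tau_*>0$ such that
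$$
M(r)\leq e^{A/\tau}J+e^{-\tau^{-\delta}}M(r-\tau),\quad\hbox{for }0<\tau\leq\min(r,\tau_*),\quad r\leq T.
$$
For $k\geq1$, let $\tau_k:=(k+k_0)^{-1-\delta/2}$, where $k_0$ is so large that $\sum_k\tau_k\leq\min(T,\tau_*)$. Then $\tau_k^{-\delta}\geq k^\delta$. Iterating $n$ times from $r=T$, we obtain
$$
M(T)\leq J\sum_{k=1}^n\exp\Big(A(k+k_0)^{1+\delta/2}-\sum_{j<k}j^\delta\Big)+\exp\Big(-\sum_{j\leq n}j^\delta\Big)\sup_Ef.
$$
The sum $\sum_{j<k}j^\delta$ is of order $k^{1+\delta}$. Hence the series converges, and the last term tends to zero as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Harnack}]
Part (a) follows from Proposition \ref{prop:Lag}, applied with $\min(T/2,T_0)$ in place of $T$, and the monotonicity of $M$.

For part (b), we claim that there is $\rho>0$ such that, for every $v\in E$,
\begin{equation}
\label{eq:Entrance}
\PP^0_v\big(X_t\in F_\rho\hbox{ for some }t\leq T/2\big)\geq1/2.
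\end{equation}
The Lipschitz bound on $b$ gives $b_i(x,p)\geq\beta-2\Lambda p_i$. Hence, under $\PP^0_v$, the total mass $m_i(t):=\int X_{t,i}\,dx$ is a continuous semimartingale with drift at least $\beta-2\Lambda m_i$.

In case (I), let $\rho:=\min(1/2,\beta/(4\Lambda),\beta T/8)$. If $v\notin F_\rho$, we may assume that $\bar v_1<\rho$. Let $\zeta$ be the first time at which $m_1=\rho$; at that time $X\in F_\rho$. The drift of $m_1$ is at least $\beta/2$ before $\zeta$, and so
$$
\rho\geq\EE^0_v\,m_1(\min(\zeta,T/2))\geq\tfrac{\beta T}4\,\PP^0_v(\zeta>T/2).
$$
This proves \eqref{eq:Entrance}.

In case (II), we have $d\langle m_i\rangle\leq\Lambda m_i\,dt$. Let $\kappa:=\min(1/2,\beta/\Lambda)$ and $\rho\in(0,1]$. By It\^o's formula, the bounded process $(m_i+\rho)^{1-\kappa}$ has drift at least
$$
(1-\kappa)\Big(\frac\beta2(m_i+\rho)^{-\kappa}-2\Lambda\Big).
$$
It follows that $\int_0^{T/2}\PP^0_v(m_i(t)\leq\rho)\,dt\leq C\rho^\kappa$, with $C$ independent of $\rho$. Summing over $i$ and taking $\rho$ small, we find a time $t\leq T/2$ at which $\PP^0_v(X_t\in F_\rho)\geq1/2$. This proves \eqref{eq:Entrance}.

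Let $\zeta$ be the first entrance time into the closed set $F_\rho$. By \eqref{eq:Entrance} and \eqref{eq:Selection}, we have $\PP_v(\zeta\leq T/2)\geq c$. For $t\geq T$, the strong Markov property and part (a), with $T/2$ in place of $T$, give
$$
P_tf(v)\geq\EE_v\big[P_{t-\zeta}f(X_\zeta);\,\zeta\leq T/2\big]\geq c\,\EE_v\big[M(t-\zeta);\,\zeta\leq T/2\big]\geq c\,M(t).
$$
This is \eqref{eq:Harnack_b}.
\end{proof}

\begin{rmk}[Failure when $\alpha=2$]
\label{rmk:Sharpness}
Let $K=2$, $\sigma=p_1p_2$ and $b=s=0$. The coefficients are Lipschitz, so the solution is unique. Start it from the constant profile $u$ with $u_1=r^2$, and let $m_t:=\int X_{t,1}\,dx$. Then $\EE\,m_t=r^2$. Since $\sigma\leq p_1$, the mild formula and Gronwall's lemma give $\EE\,m_t^2\leq C_tr^4$. Hence $\PP(m_t>0)\geq1/C_t$, while $\PP(m_t\geq r)\leq r$. The sets $B_r:=\{w\in E:0<\bar w_1<r\}$ therefore satisfy
$$
\sup_{u\in E}P_t(u,B_r)\geq1/C_t-r.
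$$
They decrease to the empty set as $r\downarrow0$, so $P_t(v,B_r)\to0$ for each fixed $v$. Thus \eqref{eq:Harnack_a} fails for every $t>0$.
\end{rmk}

\section{The boundary Harnack principle and long-time behavior}
\label{sec:Boundary}

Theorem \ref{thm:Boundary} follows from Proposition \ref{prop:Lag} once we know that an allele survives with probability proportional to its initial mass. We prove this first.

\begin{lem}[Survival probabilities]
\label{lem:Survival}
Suppose that the hypotheses of Theorem \ref{thm:Boundary} hold. For every $T>0$, there are constants $C,c>0$ and $\rho\in(0,1/2]$ such that, for all $u\in E$,
\begin{gather}
\label{eq:Survival_upper}
\PP_u(X_T\in E^\circ)\leq C\,\bar u_1\bar u_2,\\
\label{eq:Survival_lower}
\PP_u\big(X_t\in F_\rho\hbox{ for some }t\leq T\big)\geq c\,\bar u_1\bar u_2.
\end{gather}
\end{lem}

\begin{proof}
By symmetry we may assume that $\bar u_1\leq1/2$. Let $m_t:=\int X_{t,1}\,dx$. Under $\PP_u$, this process has bracket $d\langle m\rangle=\int\sigma^2\,dx\,dt$, and its drift is bounded in absolute value by $\Lambda\,d\langle m\rangle$. Hence $1-e^{-2\Lambda m}$ is a supermartingale and $e^{2\Lambda m}-1$ is a submartingale. In particular, $0$ is absorbing for $m$, and $\EE_um_t\leq C\bar u_1$. Let $q(t,u):=\PP_u(m_t>0)$, which is nonincreasing in $t$.

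\setcounter{step}{0}
\begin{step}[Extinction of a small mass]
Let $\tau$ be small, and suppose that $\bar u_1\leq c\sqrt\tau$, so that $S_tu_1\leq1/4$ for $t\in[\tau/2,\tau]$. By Lemma \ref{lem:Noise}, under $\PP^0_u$ we have $X_1\leq1/2$ on $[\tau/2,\tau]\times\TT$, except on an event of probability at most $\exp(-\tau^{-1/12})$.

As long as $X_1\leq1/2$, Jensen's inequality gives $d\langle m\rangle\geq cm^\alpha\,dt$. If also $m>0$, then $m^{\nu/2}$ has drift at most $-cm^{-\nu/2}\leq-c$. Starting from time $\tau/2$, the expected time until one of these two conditions fails is thus at most $C\,\EE^0_um_{\tau/2}^{\nu/2}\leq C\bar u_1^{\nu/2}$. Therefore
$$
\PP^0_u(m_\tau>0)\leq\exp(-\tau^{-1/12})+C\bar u_1^{\nu/2}/\tau.
$$
Let $\eps:=2^{-1-2/\nu}$. By \eqref{eq:Selection}, we have $q(\tau,u)\leq\eps$ when $\tau$ is small and $\bar u_1\leq c\tau^{2/\nu}$. Hence, for small $\tau$ and all $u\in E$,
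\begin{equation}
\label{eq:Extinction}
q(\tau,u)\leq\eps\one_{\{\bar u_1>0\}}+C\tau^{-2/\nu}\bar u_1.
\end{equation}
\end{step}

\begin{step}[The linear bounds]
The Markov property and \eqref{eq:Extinction} give
$$
q(2\tau,u)\leq\eps\,q(\tau,u)+C\tau^{-2/\nu}\bar u_1.
$$
We apply this with $\tau,\tau/2,\tau/4,\ldots$ and use that $2^{2/\nu}\eps=1/2$. We obtain $q(2\tau,u)\leq C\tau^{-2/\nu}\bar u_1$ for small $\tau$. Hence $q(T,u)\leq C\bar u_1$, which proves \eqref{eq:Survival_upper}.

The submartingale property now gives, for every $\rho\in(0,1/2]$,
$$
2\Lambda\bar u_1\leq\EE_u\big[e^{2\Lambda m_T}-1\big]\leq C(e^{2\Lambda\rho}-1)\,\bar u_1+e^{2\Lambda}\,\PP_u(m_T\geq\rho).
$$
For small $\rho$, it follows that $\PP_u(m_T\geq\rho)\geq c\bar u_1$. On this event the continuous path $m$ visits $[\rho,1/2]$ by time $T$. This proves \eqref{eq:Survival_lower}.\qedhere
\end{step}
\end{proof}

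\begin{proof}[Proof of Theorem \ref{thm:Boundary}]
Let $\rho$ be given by Lemma \ref{lem:Survival} for the time $T/2$. Let $T_1:=\min(T/4,T_0)$, where $T_0$ corresponds to this $\rho$, and let $t\geq T$. The function $P_{t-T_1}f$ vanishes at $e_1$ and $e_2$, so \eqref{eq:Survival_upper}, at time $T_1$, gives
$$
P_tf(u)\leq C\,\bar u_1\bar u_2\,M(t-T_1).
$$
Let $\zeta$ be the first entrance time into $F_\rho$. If $\zeta\leq T/2$, then Proposition \ref{prop:Lag} gives
$$
P_{t-\zeta}f(X_\zeta)\geq c\,M(t-\zeta-T_1)\geq c\,M(t-T_1).
$$
By the strong Markov property and \eqref{eq:Survival_lower}, we obtain $P_tf(v)\geq c\,\bar v_1\bar v_2\,M(t-T_1)$. The two bounds prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Densities}]
Let $v$ be the constant profile $(1/K,\ldots,1/K)$. Theorem \ref{thm:Harnack}\,(a), with $s=0$, gives $P^0_\tau(u,\cdot)\leq HP^0_\tau(v,\cdot)$ for all $u$. Approximating a bounded Borel function $g$ in $L^1(P^0_\tau(v,\cdot))$ by functions in $C_b(E)$, we see that $P^0_\tau g$ is a uniform limit of continuous functions. By Lemma \ref{lem:Girsanov}, the continuous functions $P^0_\tau P_{t-\tau}f$ converge uniformly to $P_tf$ as $\tau\downarrow0$. This proves the strong Feller property.

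In case (a), inequality \eqref{eq:Harnack_b} with $T=1$ implies Doeblin's condition. Hence there is a unique invariant probability measure $\pi$, and $|P_tg-\pi(g)|\leq Ce^{-ct}\sup g$ for all bounded $g\geq0$. Integrating $P_t(u,B)\leq HP_t(v,B)$ against $\pi$, in $u$ or in $v$, gives the two-sided bound. The last assertion follows by taking $g=P_1\one_B\leq C\pi(B)$.

In case (b), choose $T\leq1$ so small that $P_T(v,E^\circ)>0$, which is possible by Lemma \ref{lem:Noise} and \eqref{eq:Selection}. By Theorem \ref{thm:Boundary}, the map $\mu\mapsto(\mu P_T)|_{E^\circ}$ sends the cone of nonzero finite measures on $E^\circ$ into a subset of finite diameter for Hilbert's projective metric. By Birkhoff's theorem \cite{Birkhoff}, it is a strict contraction for this metric. It has a unique invariant ray, spanned by a probability measure $\pi^\circ$. The killed semigroup commutes with this map and does not increase the metric. Hence $\pi^\circ$ is the unique quasi-stationary distribution, and the conditioned law at time $t\geq1$ lies within distance $Ce^{-ct}$ of $\pi^\circ$. Two probability measures at distance $d$ have relative density between $e^{-d}$ and $e^d$, which gives the stated bound.
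\end{proof}

\end{document}
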